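# The sharp interface limit of the Cahn–Hilliard system with double obstacle and logarithmic potentials: an optimal error estimate that is uniform in the deep quench

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the convective Cahn–Hilliard system converges to the Mullins–Sekerka flow for as long as that flow is smooth and stays away from the boundary of the container. The initial data need only converge in $L^1$ and in energy. The $L^1$ error is linear in the interface width and in the initial error, and the order in the width is optimal. The constants stay bounded along the deep quench from logarithmic potentials to the double obstacle, so the nondifferentiable limit case is covered, as is the quartic potential. The proof combines an adapted energy functional with an adjoint system on the limit interface. It needs no matched expansions or spectral estimates, and it also gives weak–strong uniqueness for the limit problem in every dimension.

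## 1. Introduction

Let $\Omega\subset\mathbb R^d$, $d\ge2$, be a smooth bounded domain with outer normal $\nu$, and put $Q:=\Omega\times(0,T)$. For $\varepsilon\in(0,1]$ and a given solenoidal velocity $u$, which may be zero, we consider the system
$$\partial_t\rho+u\cdot\nabla\rho=\Delta\mu,\qquad \mu\in-\varepsilon\Delta\rho+\varepsilon^{-1}\partial W(\rho)\quad\text{in }Q,\tag{1.1}$$
$$\partial_\nu\rho=\partial_\nu\mu=0\quad\text{on }\partial\Omega\times(0,T),\qquad\rho(0)=\rho_0.\tag{1.2}$$
Its free energy is
$$E(\rho):=\int_\Omega e,\qquad e:=\frac\varepsilon2|\nabla\rho|^2+\frac1\varepsilon W(\rho).$$
Up to a choice of units, the potentials of main interest are
$$F_\alpha(s):=\alpha h(s)+\tfrac12(1-s^2)+I_{[-1,1]}(s),\qquad h(s):=(1+s)\ln(1+s)+(1-s)\ln(1-s),\tag{1.3}$$
where $I_{[-1,1]}$ is the indicator function. The potential is logarithmic for $\alpha>0$. Its deep quench limit $F_0$ is the double obstacle potential of [4].

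As $\varepsilon\searrow0$, one expects $\rho$ to approach a function $\chi$ that equals $1$ in a set $\Omega_t^+$ and $-1$ in $\Omega_t^-:=\Omega\setminus\overline{\Omega_t^+}$. With the normalization of Section 2, the interface $\Gamma_t=\partial\Omega_t^+$ should obey the Mullins–Sekerka law
$$\begin{gathered}\Delta\bar\mu=0\ \text{ in }\Omega\setminus\Gamma_t,\qquad\partial_\nu\bar\mu=0\ \text{ on }\partial\Omega,\\ \bar\mu=\kappa,\qquad V=u\cdot n+\tfrac12(\partial_n\bar\mu^--\partial_n\bar\mu^+)\ \text{ on }\Gamma_t.\end{gathered}\tag{1.4}$$
Here $n$ points into $\Omega_t^+$, $V$ is the velocity in the direction $n$, and $\kappa$ is the sum of the principal curvatures, positive for a ball.

For $u=0$, this limit was derived formally by Pego [19]. The rigorous results concern smooth potentials. Alikakos, Bates and Chen [2] proved convergence to the classical solution for initial data constructed from a matched expansion of high order. Stoth [21] treated radial solutions. For general data of bounded energy, Chen [5] obtained subsequences converging to a varifold solution, without identifying it with the classical one. Le [14] obtained (1.4) under additional hypotheses on the limit. For the double obstacle, the Allen–Cahn equation was handled by comparison arguments [6], which are not available for (1.1).

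Fischer, Laux and Simon [12] obtained optimal rates for the Allen–Cahn equation by a relative energy method. For (1.4) itself, Fischer, Hensel, Laux and Simon [11] proved weak–strong uniqueness in low dimensions, through a reduction to graphs. To our knowledge, two questions have remained open:

* Does (1.1) converge to the classical solution of (1.4) for all data that converge in $L^1$ and in energy, and at what rate?
* Does it converge to that solution at all when $W$ is the double obstacle?

We answer both. Theorem 2.4 gives
$$\|\rho-\chi\|_{L^1(Q)}+\|\nabla(\mu-\bar\mu)\|_{L^2(Q)}^2\le C\delta,\qquad\delta:=\varepsilon+\|\rho_0-\chi(0)\|_1+\big(E(\rho_0)-2|\Gamma_0|\big)^+,\tag{1.5}$$
for small $\delta$, with $C$ independent of the quench parameter $\alpha$.

Our argument shares two features with the deep quench approach to optimal control of Colli, Gilardi and Sprekels [8]. They reach the obstacle through logarithmic potentials, keeping only information that is uniform in $\alpha$. They also single out a prescribed limit by adding a squared distance to the functional, a device due to Barbu [3]. We do both. The information that survives the quench consists of the energy inequality and the identity for inner variations, neither of which contains a derivative of $W$. The adapted functional is the free energy, tilted by $\bar\mu$, plus a squared distance from $\chi$.

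This functional controls the relative energy of [12]. Its growth, however, involves the *first* power of the $L^1$ error, which it does not control. We bound that error by duality, using the harmonic extension of an adjoint state on $\Gamma_t$. Duality arguments of this kind were used in [16, 17] to study relaxation to a kink and to a plane. The new point is that all remainders are bounded *linearly* by the relative energy, the dissipation and the $L^1$ error, without any regularity of the diffuse interface. The smoothing effect of the adjoint system then closes the estimate.

Section 2 contains the setting, the deep quench limit and the main theorem. Section 3 studies the adapted functional at a fixed time. Section 4 introduces the adjoint system and completes the proof.

We write $\|\cdot\|_m$ for the norm of $L^m$ and $\|\cdot\|_*$ for that of $H^1(\Omega)^*$. Let $M$ be a smooth compact manifold, with or without boundary. The compactness of $W^{1,1}(M)\subset L^1(M)$ and the usual contradiction argument give, for every $\gamma>0$ and all bounded $g\in W^{1,1}(M)$,
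$$\|g\|_1\le\gamma\|\nabla g\|_1+C_\gamma\|g\|_{C^1(M)^*},\qquad\|g\|_2^2\le\gamma\|\nabla(g^2)\|_1+C_\gamma\|g\|_1^2.\tag{1.6}$$
The first inequality also holds for $g\in BV(M)$.

## 2. General setting and the Cahn–Hilliard system

We make the following assumptions.

**(A1)** $u\in C^\infty(\overline Q)^d$, $\operatorname{div}u=0$, and $u\cdot\nu=0$ on $\partial\Omega$.

**(A2)** $W:\mathbb R\to[0,+\infty]$ is lower semicontinuous, its restriction to $[-1,1]$ is continuous, and $W(\pm1)=0$. For some $K>0$,
$$\int_{-1}^1\sqrt{2W}=2,\qquad W\le K\ \text{ on }[-1,1],\qquad W(s)\ge K^{-1}(1-|s|)^2\ \text{ on }\mathbb R.$$

**(A3)** The nonempty open sets $\Omega_t^+\Subset\Omega$ have smooth boundaries $\Gamma_t$, which depend smoothly on $t\in[0,T]$ and solve (1.4).

For the local existence of smooth solutions with $u=0$, see [7, 10]. We do not assume that $\Gamma_t$ is connected.

For $\varphi\in C^\infty(\Gamma_t)$, let $\mathcal H\varphi$ be the continuous function that equals $\varphi$ on $\Gamma_t$, is harmonic in $\Omega\setminus\Gamma_t$, and has zero normal derivative on $\partial\Omega$. Define $\Lambda\varphi$ by
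$$\int_\Omega\nabla\mathcal H\varphi\cdot\nabla\phi=\int_{\Gamma_t}(\Lambda\varphi)\,\phi\qquad\forall\,\phi\in H^1(\Omega).\tag{2.1}$$
Then (1.4) reads $\bar\mu=\mathcal H\kappa$ and $2V=2u\cdot n+\Lambda\kappa$. The function $\bar\mu$ is Lipschitz continuous on $\overline Q$.

**Definition 2.1.** Let $\rho_0\in H^1(\Omega)$ satisfy $E(\rho_0)<\infty$. A *dissipative solution* is a pair
$$\rho\in L^\infty(0,T;H^1(\Omega))\cap H^1(0,T;H^1(\Omega)^*),\qquad\mu\in L^2(0,T;H^1(\Omega)),$$
such that $\rho(0)=\rho_0$ and, for almost every $t$,
$$\langle\partial_t\rho,\phi\rangle+\int_\Omega(\nabla\mu-\rho u)\cdot\nabla\phi=0\qquad\forall\,\phi\in H^1(\Omega),\tag{2.2}$$
$$\int_\Omega\big(e\operatorname{div}X-\varepsilon\nabla\rho\cdot(\nabla X)\nabla\rho\big)=\int_\Omega\rho\operatorname{div}(\mu X)\qquad\forall\,X\in C_c^1(\Omega)^d,\tag{2.3}$$
$$E(\rho(t))+\int_0^t\!\!\int_\Omega|\nabla\mu|^2\le E(\rho_0)+\int_0^t\!\!\int_\Omega\rho\,u\cdot\nabla\mu.\tag{2.4}$$

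Since $\|\rho\|_2^2\le C(1+E(\rho))$, Young's inequality and Gronwall's lemma yield
$$\operatorname*{ess\,sup}_{(0,T)}E(\rho)+\int_Q|\nabla\mu|^2\le C\big(1+E(\rho_0)\big).\tag{2.5}$$

We now normalize (1.3). For $\alpha\in[0,1/4]$, let $\pm s_\alpha$ be the minimum points of $F_\alpha$, and put
$$W_\alpha(s):=c_\alpha\big(F_\alpha(s_\alpha s)-F_\alpha(s_\alpha)\big),$$
where $c_\alpha$ is determined by $\int_{-1}^1\sqrt{2W_\alpha}=2$. Passing from $F_\alpha$ to $W_\alpha$ only changes the units in (1.1).

**Lemma 2.2.** *The potentials $W_\alpha$, $0\le\alpha\le1/4$, satisfy* (A2) *with a common constant $K$. Moreover, $s_\alpha\to1$ and $c_\alpha\to c_0=16/\pi^2$ as $\alpha\searrow0$.*

PROOF: The case $\alpha=0$ is immediate. For $\alpha>0$, the function $F_\alpha'$ is strictly convex on $(0,1)$, vanishes at $0$, and tends to $+\infty$ at $1$. It also satisfies $F_\alpha'(1/2)<-1/5$ and $F_\alpha'(9/10)<0$. Hence $s_\alpha>9/10$, and by convexity
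$$\frac{F_\alpha'(s)}{s-s_\alpha}\ge\frac25\qquad\text{for }s\in[1/2,1),\ s\ne s_\alpha.$$
Since $F_\alpha$ is even and decreases on $[0,s_\alpha]$, it follows that $F_\alpha(s)-F_\alpha(s_\alpha)\ge\frac1{32}(s_\alpha-|s|)^2$ for all $s$. On $[-s_\alpha,s_\alpha]$ this difference is at most $1/2$. Thus $c_\alpha$ is bounded above and away from zero, which gives (A2). The limits follow from the uniform convergence $F_\alpha\to F_0$ on $[-1,1]$. ∎

We recall a known existence result [1]. Let $d\le3$ and $\alpha>0$, and let $\rho_0$ have finite energy and mean value in $(-1,1)$. Then (1.1)–(1.2) with $W=W_\alpha$ has a unique weak solution. It has the regularity of Definition 2.1 and satisfies (2.2), (2.4) and
$$\rho\in L^2(0,T;H^2(\Omega)),\qquad W'(\rho)\in L^2(Q).\tag{2.6}$$
The limit $\alpha\searrow0$ goes back to [9]. We carry it out along the lines of [8], in order to check that it preserves (2.3).

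**Theorem 2.3.** *Assume* (A1), *$d\le3$ and $0\le\alpha\le1/4$. Let $\rho_0$ have finite energy and mean value $m_0\in(-1,1)$. Then* (1.1)–(1.2) *with $W=W_\alpha$ has a weak solution that is dissipative. The components $\rho$ and $\nabla\mu$ of a weak solution are unique.*

PROOF: Let $\alpha>0$. By (2.6) and truncation, $\nabla W(\rho)=W'(\rho)\nabla\rho\in L^1(\Omega)^d$ for almost every $t$. Therefore
$$\operatorname{div}(eI-\varepsilon\nabla\rho\otimes\nabla\rho)=\mu\nabla\rho,$$
which gives (2.3).

For the obstacle, let $(\rho^\alpha,\mu^\alpha)$, $\alpha>0$, be the solutions with the same datum $\rho_0$. Put $B_\alpha(s):=c_\alpha\alpha h(s_\alpha s)$. This function is convex, and $0\le B_\alpha\le C\alpha$ on its domain. In this proof only, constants may depend on $\varepsilon$ and $\rho_0$.

FIRST ESTIMATE: By (2.5) and (2.2), $\rho^\alpha$ is bounded in the space of Definition 2.1, and $\nabla\mu^\alpha$ is bounded in $L^2(Q)^d$.

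SECOND ESTIMATE: Convexity gives $(1-|m_0|)|B_\alpha'(s)|\le B_\alpha'(s)(s-m_0)+C$. Testing the second equation in (1.1) by $\rho^\alpha-m_0$, which has zero mean, we find
$$\|B_\alpha'(\rho^\alpha)\|_1\le C(1+\|\nabla\mu^\alpha\|_2).$$
This controls the mean value of $\mu^\alpha$, so $\mu^\alpha$ is bounded in $L^2(0,T;H^1(\Omega))$.

THIRD ESTIMATE: Testing the same equation by truncations of $B_\alpha'(\rho^\alpha)$ bounds this function in $L^2(Q)$. By elliptic regularity, $\rho^\alpha$ is bounded in $L^2(0,T;H^2(\Omega))$.

By the Aubin–Lions lemma, a subsequence of $\rho^\alpha$ converges strongly in $L^2(0,T;H^1(\Omega))$ to some $\rho$ with $|\rho|\le1$. We may also assume $\mu^\alpha\rightharpoonup\mu$ and $B_\alpha'(\rho^\alpha)\rightharpoonup\omega$. For measurable $\phi$ with $|\phi|\le1$,
$$\int_QB_\alpha'(\rho^\alpha)(\rho^\alpha-\phi)\ge\int_Q\big(B_\alpha(\rho^\alpha)-B_\alpha(\phi)\big)\ge-C\alpha.$$
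Hence $\omega\in\partial I_{[-1,1]}(\rho)$, and $(\rho,\mu)$ solves the obstacle system. Since $W_\alpha(\rho^\alpha)\to W_0(\rho)$ in $L^1(Q)$, the relations (2.3) and (2.4) pass to the limit.

Uniqueness follows in the usual way. One tests the difference of two equations (2.2) by the inverse Neumann Laplacian of the difference of the solutions, and uses the monotonicity of $\partial I_{[-1,1]}$. ∎

The first paragraph of this proof applies, in any dimension, to solutions satisfying (2.6). It also applies to the quartic potential $W(s)=\frac98(1-s^2)^2$, which satisfies (A2). We can now state the main result.

**Theorem 2.4.** *Let $d\ge2$ and assume* (A1)–(A3). *There are $\delta_0,C>0$, depending only on $\Omega$, $T$, $u$, $(\Gamma_t)$ and $K$, with the following property. If $(\rho,\mu)$ is a dissipative solution and the number $\delta$ in* (1.5) *satisfies $\delta\le\delta_0$, then*
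$$\int_Q|\rho-\chi|+\int_Q|\nabla(\mu-\bar\mu)|^2+\int_0^T\big|E(\rho(t))-2|\Gamma_t|\big|\,dt\le C\delta,\tag{2.7}$$
$$\sup_{0\le t\le T}\big(\|(\rho-\chi)(t)\|_1^2+\|(\rho-\chi)(t)\|_*^2\big)\le C\delta.\tag{2.8}$$
*In particular, the same constants serve for all $W_\alpha$, $0\le\alpha\le1/4$.*

**Remark 2.5.** No relation between $\alpha$ and $\varepsilon$ is needed, so the deep quench and sharp interface limits may be taken in either order or jointly. Convergence of the energies at positive times is part of the conclusion.

**Remark 2.6.** For the potentials just mentioned, let $\theta:\mathbb R\to[-1,1]$ solve $\theta'=\sqrt{2W(\theta)}$ with $\theta(0)=0$. Let $z$ be the signed distance from $\Gamma_0$, positive in $\Omega_0^+$. Then $\rho_0=\theta(z/\varepsilon)$ has $\delta\le C\varepsilon$. Remark 4.2 shows that the resulting $L^1(Q)$ error of order $\varepsilon$ is optimal.

## 3. The adapted functional

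In this section we fix $t$ and omit it from the notation. We consider any $\rho\in H^1(\Omega)$ with $E(\rho)\le E^*$. Constants may depend on $E^*$ and on the data listed in Theorem 2.4. They are uniform in $t$, because the configurations at different times are related by a smooth family of diffeomorphisms.

Let $z$ be the signed distance from $\Gamma$, positive in $\Omega^+$. Choose $r>0$ such that $z$ is smooth on $\{|z|\le2r\}\subset\Omega$. In $U:=\{|z|<r\}$ we put $n=\nabla z$ and use the coordinates $x=y+zn(y)$, $y\in\Gamma$. The subscript $\tau$ denotes the component orthogonal to $n$. Then
$$dx=J\,dy\,dz,\qquad J=1+O(|z|),\qquad\nabla_\tau=(I+O(|z|))\nabla_y,\qquad\Delta z=-\kappa\ \text{ on }\Gamma.\tag{3.1}$$
We also note that $\int_\Omega\chi\operatorname{div}Y=-2\int_\Gamma Y\cdot n$ whenever $Y\cdot\nu=0$ on $\partial\Omega$.

Fix $\zeta\in C_c^\infty(-r,r)$ with $\zeta(0)=1$ and $0\le\zeta(z)\le1-z^2/r^2$ on $(-r,r)$. Then $|\zeta'(z)|\le C|z|$. Put $\xi:=\zeta(z)n$.

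Define $\psi(s):=-1+\int_{-1}^s\sqrt{2W}$ on $[-1,1]$ and $\psi(s):=\operatorname{sign}s$ elsewhere, and let $v:=\psi(\rho)$. The function $\psi$ is Lipschitz continuous and fixes $\pm1$, so (A2) gives
$$|\rho-v|+(1-|v|)\le C\sqrt{W(\rho)},\qquad|v-\chi|\le C|\rho-\chi|.\tag{3.2}$$

Following [12], we introduce the relative energy
$$\mathcal E:=\int_\Omega\hat e,\qquad\hat e:=e-\xi\cdot\nabla v.$$
With $a:=\sqrt\varepsilon\,\nabla\rho$ and $b:=\sqrt{2W(\rho)/\varepsilon}$, we have $e=\frac12(|a|^2+b^2)$. Moreover, $\nabla v=ba$ where $|\rho|<1$, and $\nabla v=0$ elsewhere. Hence $|\nabla v|\le e$ and $0\le\mathcal E\le2E^*$. Furthermore,
$$(1-\zeta)e\le\hat e,\qquad z^2e\le C\hat e\qquad\text{in }\Omega,\tag{3.3}$$
$$|a-bn|^2\le4\hat e,\qquad|\nabla_\tau v|\le C\sqrt{e\,\hat e},\qquad(\partial_zv)^-\le\hat e\qquad\text{in }U.\tag{3.4}$$
For the first inequality in (3.4), observe that $\frac12|a-bn|^2=\hat e-(1-\zeta)\partial_zv$ where $|\rho|<1$, and that $\hat e=e$ elsewhere.

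We will use the error measures
$$L:=\|v-\chi\|_1,\qquad S:=\int_\Omega|z|\,|v-\chi|,\qquad N:=\|\rho-\chi\|_*,$$
and the following functions on $\Gamma$:
$$w(y):=\int_{-r}^r\zeta\,(v-\chi)\,dz,\qquad q(y):=\int_{-r}^r\hat e\,dz,\qquad k(y):=\int_{-r}^r\sqrt{W(\rho)}\,dz.$$
The function $w$ plays the role of twice the height of the diffuse interface over $\Gamma$. Clearly $\|q\|_1\le C\mathcal E$. Since $\int_{-r}^re\,dz=q-\int_{-r}^r\zeta'v\,dz\le q+C$, we obtain from (3.4)
$$\int_{-r}^r|\nabla_yv|\,dz\le C\sqrt{q(1+q)},\qquad\|\nabla_\Gamma w\|_1\le C\sqrt{\mathcal E}.\tag{3.5}$$

**Lemma 3.1.** *We have*
$$\|k\|_{L^2(\Gamma)}+\|\sqrt{W(\rho)}\|_{L^2(\Omega\setminus U)}+\|\sqrt{W(\rho)}\|_1\le C\big(\varepsilon+\sqrt{\varepsilon\mathcal E}\big),\tag{3.6}$$
$$\|\rho-v\|_2^2\le C\varepsilon,\qquad\|\rho-\chi\|_1\le L+C(\varepsilon+\mathcal E),\qquad\|\rho-\chi\|_2^2\le C(\varepsilon+L).\tag{3.7}$$

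PROOF: By (3.3) and (3.4),
$$\sqrt{2W(\rho)}\le\varepsilon\zeta\,\partial_z\rho+C\sqrt{\varepsilon\hat e}\qquad\text{in }U.$$
We integrate in $z$, move the derivative onto $\zeta$, and use
$$|\zeta'\rho|\le C|z|\big(1+\sqrt{W(\rho)}\big)\le C+C\sqrt{\varepsilon\hat e}.$$
This gives $k\le C(\varepsilon+\sqrt{\varepsilon q})$. Outside $U$ we have $W(\rho)\le\varepsilon\hat e$, and (3.6) follows. Finally, (3.7) follows from (3.2), (3.6) and $\int_\Omega W(\rho)\le\varepsilon E^*$. ∎

The function $v-\chi$ is bounded in $BV(\Omega)$, and $\|v-\chi\|_*\le N+C\sqrt\varepsilon$. Hence (1.6) shows that
$$L\to0\quad\text{uniformly as }N+\varepsilon\to0.\tag{3.8}$$

**Lemma 3.2.** *It holds that*
$$L\le C\big(\|w\|_{L^1(\Gamma)}+\mathcal E+\varepsilon\big).\tag{3.9}$$
*Moreover, for every $\gamma>0$ there are $\sigma_\gamma,C_\gamma>0$ such that*
$$S+L^2\le\gamma\mathcal E+C_\gamma(N^2+\varepsilon)\qquad\text{if }N+\varepsilon\le\sigma_\gamma.\tag{3.10}$$

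PROOF: Put $f:=|v-\chi|\in[0,2]$. By (3.4), for almost every $y$,
$$v(y,z_2)\ge v(y,z_1)-q(y)\qquad\text{for }-r<z_1<z_2<r.\tag{3.11}$$

FIRST ESTIMATE: If $v(y,0)\ge0$, then (3.11) gives $f\le1-|v|+2q$ for $z>0$. If $v(y,0)<0$, the same bound holds for $z<0$. By (3.2), one of the two integrals in
$$w=\int_{-r}^0\zeta f\,dz-\int_0^r\zeta f\,dz$$
is therefore at most $C(k+q)$. Consequently,
$$\int_{-r}^r\zeta f\,dz\le|w|+C(k+q).$$

Choose $r_0>0$ with $\zeta\ge1/2$ on $[-2r_0,2r_0]$. We have just bounded the integral of $f$ over $\{|z|<2r_0\}$ by the right-hand side of (3.9). On $\{|z|>r_0\}$ we have $|\nabla f|\le C\hat e$, and every component of this set meets $\{|z|<2r_0\}$. Poincaré's inequality now gives (3.9).

SECOND ESTIMATE: Let $\ell(y):=\int_{-r}^rf\,dz\le4r$. By (3.11), $f(y,z)\le f(y,z')+q(y)$ for $z'$ between $0$ and $z$. Hence $|z|f\le\ell+|z|q$. We also have $f\le f^2+C\sqrt{W(\rho)}$, because $f=1-|v|$ wherever $f<1$. For $r_1\in(0,r)$, it follows that
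$$\int_{-r_1}^{r_1}|z|f\,dz\le\ell^2+2r_1^2q+Ck.$$

By (3.5), $|\nabla_\Gamma(\ell^2)|\le C(\ell^2+q)$. The second inequality in (1.6) thus yields, for every $\gamma>0$,
$$\|\ell\|_2^2\le\gamma\mathcal E+C_\gamma L^2.$$
On $\{|z|>r_1\}$ we have $|\nabla(f^2)|\le Cr_1^{-2}\hat e$, and the same inequality gives
$$\int_{\{|z|>r_1\}}f^2\le\gamma\mathcal E+C_{\gamma,r_1}L^2.$$
Taking $r_1$ small and using (3.6), we conclude that, for every $\gamma>0$,
$$S\le\gamma\mathcal E+C_\gamma(L^2+\varepsilon).\tag{3.12}$$

THIRD ESTIMATE: For $\eta\in C^1(\Gamma)$ we have $\int_\Gamma w\eta=\int_U(v-\chi)\zeta\eta/J$. Hence $\|w\|_{C^1(\Gamma)^*}\le C(N+\sqrt\varepsilon)$. By (1.6), (3.5) and (3.9), for every $\gamma'>0$,
$$L\le C\gamma'\sqrt{\mathcal E}+C_{\gamma'}(N+\sqrt\varepsilon)+C\mathcal E.$$
Multiplying by $L$ and using Young's inequality, we obtain
$$L^2\le C(\gamma'^2+L)\,\mathcal E+C_{\gamma'}(N^2+\varepsilon).$$
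By (3.8), the coefficient of $\mathcal E$ can be made as small as we wish. Together with (3.12), this proves (3.10). ∎

For $A>0$, we define the tilted energy and the *adapted functional*
$$\mathcal J:=E(\rho)-2|\Gamma|-\int_\Omega\bar\mu(\rho-\chi),\qquad\widetilde{\mathcal J}:=\mathcal J+AN^2.$$

**Corollary 3.3.** *There are $A,\sigma>0$ such that $N+\varepsilon\le\sigma$ implies*
$$\widetilde{\mathcal J}\ge\tfrac12(\mathcal E+N^2)-C\varepsilon,\qquad S+L^2\le C(\mathcal E+N^2+\varepsilon).\tag{3.13}$$

PROOF: Integration by parts gives
$$E(\rho)-2|\Gamma|=\mathcal E-\int_\Omega(v-\chi)\operatorname{div}\xi.\tag{3.14}$$
The Lipschitz function $\operatorname{div}\xi+\bar\mu$ vanishes on $\Gamma$. Thus $\mathcal J\ge\mathcal E-CS-C\|\rho-v\|_1$, and we conclude from (3.2), (3.6) and (3.10). ∎

Next we derive a linearized Gibbs–Thomson law. Given $\mu\in H^1(\Omega)$, set
$$\tilde\mu:=\mu-\bar\mu,\qquad D:=\|\nabla\tilde\mu\|_2,\qquad R:=\varepsilon+\mathcal E+L+\sqrt{\varepsilon+L}\;D.$$
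It is essential that only one derivative of the test function appears on the right-hand side below.

**Lemma 3.4.** *After decreasing $\sigma$, the following holds. If $N+\varepsilon\le\sigma$ and $(\rho,\mu)$ satisfies* (2.3), *then*
$$\Big|2\int_\Gamma\tilde\mu\,\eta+\int_\Gamma w\,\Delta_\Gamma\eta\Big|\le C\|\eta\|_{C^1(\Gamma)}\,R\qquad\forall\,\eta\in C^\infty(\Gamma).\tag{3.15}$$

PROOF: Extend $\eta$ constantly along the normals, and put
$$X:=\eta\,\xi,\qquad Z:=\eta\,\Delta z\,\xi-\zeta\nabla\eta.$$
Since $n\cdot\nabla\eta=0$ and $(D^2z)n=0$, we have
$$e\operatorname{div}X-a\cdot(\nabla X)a=\eta\zeta'\big(e-(a\cdot n)^2\big)+\eta\zeta e\,\Delta z-\eta\zeta\,a_\tau\cdot(D^2z)a_\tau-\zeta(a\cdot n)\,a_\tau\cdot\nabla\eta.$$
Note that $2e-2(a\cdot n)^2=|a_\tau|^2+(b-a\cdot n)(b+a\cdot n)$. By (3.3) and (3.4), each of the four quantities
$$|z|\,|e-(a\cdot n)^2|,\qquad|\zeta e-\xi\cdot\nabla v|,\qquad|a_\tau|^2,\qquad|(a\cdot n)a_\tau-\nabla_\tau v|$$
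is at most $C\hat e$. Hence
$$\big|e\operatorname{div}X-a\cdot(\nabla X)a-Z\cdot\nabla v\big|\le C\|\eta\|_{C^1}\,\hat e.\tag{3.16}$$

Integrating by parts and replacing $v$ by $\chi$, we find
$$\int_\Omega\eta\,\Delta z\,\xi\cdot\nabla v=-2\int_\Gamma\kappa\eta+O(\|\eta\|_\infty L).$$
By (3.1), the integral $\int_\Omega\zeta\nabla\eta\cdot\nabla v$ differs from $\int_\Gamma\nabla_\Gamma w\cdot\nabla_\Gamma\eta$ by at most
$$C\|\eta\|_{C^1}\int_U|z|\,|\nabla_\tau v|\le C\|\eta\|_{C^1}\mathcal E.$$
Therefore
$$\Big|\int_\Omega Z\cdot\nabla v+2\int_\Gamma\kappa\eta-\int_\Gamma w\,\Delta_\Gamma\eta\Big|\le C\|\eta\|_{C^1}(\mathcal E+L).\tag{3.17}$$

The right-hand side of (2.3) equals
$$-2\int_\Gamma\mu\eta+\int_\Omega(\rho-\chi)\operatorname{div}(\mu X).$$
Let $c$ be the mean value of $\tilde\mu$ on $\Gamma$, so that $\|\tilde\mu-c\|_{H^1(\Omega)}\le CD$. We write $\mu=\bar\mu+c+(\tilde\mu-c)$ in the last integral and recall that $\bar\mu=\kappa$ on $\Gamma$. Then (3.16) and (3.17) bound the left-hand side of (3.15) by
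$$C\|\eta\|_{C^1}\big(\mathcal E+L+(1+|c|)\|\rho-\chi\|_1+\|\rho-\chi\|_2D\big).$$

The choice $\eta=1$ gives $|c|\le C(1+D)+C|c|\,\|\rho-\chi\|_1$. By (3.7) and (3.8), the last term can be absorbed if $\sigma$ is small. Thus $|c|\le C(1+D)$. Now (3.15) follows from (3.7) and $\|\rho-\chi\|_1\le C\|\rho-\chi\|_2$. ∎

Finally, we compare bulk integrals against harmonic functions with surface integrals against $w$. We use two classical facts. The first consists of the Schauder estimates [13]
$$\|\mathcal H\varphi\|_{C^{j,1/2}(\overline{\Omega^\pm})}\le C\|\varphi\|_{C^{j,1/2}(\Gamma)},\qquad j=1,2.\tag{3.18}$$
The second is the maximal inequality for Poisson integrals [20, Ch. I],
$$\Big\|\sup_{|z|<r}|\mathcal H\varphi(\cdot,z)|\Big\|_{L^2(\Gamma)}+\|\mathcal H\varphi\|_{L^2(\Omega)}\le C\|\varphi\|_{L^2(\Gamma)}.\tag{3.19}$$
The Neumann condition on $\partial\Omega$ is harmless here. Replacing it by a zero Dirichlet condition changes $\mathcal H\varphi$ by a function bounded by $C\|\varphi\|_{L^1(\Gamma)}$.

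**Lemma 3.5.** *Let $\varphi\in C^\infty(\Gamma)$ and $\vartheta:=(\Delta_\Gamma-1)^{-1}\varphi$. Then*
$$\Big|\int_\Omega(\rho-v)\,\mathcal H\varphi\Big|\le C\big(\varepsilon+\sqrt{\varepsilon\mathcal E}\big)\|\varphi\|_{L^2(\Gamma)},\tag{3.20}$$
$$\Big|\int_\Omega(v-\chi)\,\mathcal H\varphi-\int_\Gamma w\varphi\Big|\le C\sqrt{(\mathcal E+S)(\mathcal E+L)}\;\|\vartheta\|_{C^{1,1/2}(\Gamma)}.\tag{3.21}$$

PROOF: Inequality (3.20) follows from (3.2), (3.6) and (3.19).

For (3.21), assume $\|\vartheta\|_{C^{1,1/2}}=1$ and put $\Theta:=\mathcal H\vartheta$. We use (3.18) and apply the interior estimates for harmonic functions to $\Theta$ minus its first-order Taylor polynomial. In $U\setminus\Gamma$, this gives
$$\sum_{j\le3}|D^j\Theta|\le C|z|^{-3/2},\qquad|\Theta(y,z)-\vartheta(y)|+|\nabla_y(\Theta(y,z)-\vartheta(y))|\le C|z|^{1/2}.\tag{3.22}$$

Let $\mathcal D:=\zeta J^{-1}(\Delta_\Gamma-1)$, where $\Delta_\Gamma$ acts on the variable $y$. This is a second-order operator whose coefficients are smooth and compactly supported in $U$. The function $\mathcal D\Theta-\mathcal H\varphi$ vanishes on $\Gamma$ and has zero normal derivative on $\partial\Omega$. Away from $\Gamma$, its Laplacian is $[\Delta,\mathcal D]\Theta$. The commutator has order three, so this Laplacian is bounded by $C|z|^{-3/2}$.

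We construct a barrier. Let $\beta_0$ solve $-\Delta\beta_0=1$ in $\Omega\setminus\Gamma$, with $\beta_0=0$ on $\Gamma$ and $\partial_\nu\beta_0=0$ on $\partial\Omega$. Then $0\le\beta_0\le C|z|$. Since
$$-\Delta(\zeta|z|^{1/2})=\tfrac14|z|^{-3/2}+O(|z|^{-1/2})\qquad\text{in }\Omega\setminus\Gamma,$$
the function $\beta:=5\zeta|z|^{1/2}+C_1\beta_0$ satisfies $-\Delta\beta\ge|z|^{-3/2}$ there if $C_1$ is large. The maximum principle gives
$$|\mathcal D\Theta-\mathcal H\varphi|\le C\beta\le C|z|^{1/2}.\tag{3.23}$$

On the other hand, by the definition of $w$,
$$\int_\Omega(v-\chi)\,\mathcal D\Theta-\int_\Gamma w\varphi=\int_{-r}^r\!\int_\Gamma\zeta\,(v-\chi)\,(\Delta_\Gamma-1)\big(\Theta(\cdot,z)-\vartheta\big)\,dy\,dz.$$
We integrate by parts in $y$, noting that $\chi$ does not depend on $y$. By (3.22), (3.23) and (3.4), the left-hand side of (3.21) is at most
$$C\int_\Omega|z|^{1/2}|v-\chi|+C\int_U|z|^{1/2}|\nabla_\tau v|\le C\sqrt{SL}+C\sqrt{\mathcal E}\,\Big(\int_\Omega|z|\,e\Big)^{1/2}.$$
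Since $|z|\xi$ vanishes on $\Gamma$,
$$\int_\Omega|z|\,e=\int_\Omega|z|\,\hat e-\int_\Omega(v-\chi)\operatorname{div}(|z|\xi)\le C(\mathcal E+L).$$
This proves (3.21). ∎

## 4. The adjoint system and the error estimate

Let $\partial_t^\circ$ denote the time derivative along the normal motion $Vn$ of $\Gamma_t$. For $t_1\in(0,T]$ and a smooth function $g$ on the moving interface, the adjoint system is
$$\partial_t^\circ p+\tfrac12\Delta_\Gamma\Lambda p=-g\quad\text{on }\Gamma_t,\ 0\le t\le t_1,\qquad p(t_1)=0.\tag{4.1}$$
It depends on neither $\varepsilon$ nor $W$.

**Lemma 4.1.** *Problem* (4.1) *has a solution that is $C^1$ in time with values in the smooth functions. If $\lambda\ge1$ and $|g(t)|\le\exp(-\lambda t)$, then*
$$\|p(t)\|_{C^{2,1/2}(\Gamma_t)}\le C\lambda^{-1/8}\exp(-\lambda t),\qquad\int_0^{t_1}\|\partial_t^\circ p\|_{L^2(\Gamma_t)}^2\,dt\le C,\tag{4.2}$$
*with $C$ independent of $\lambda$, $t_1$ and $g$.*

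PROOF: The operator $\Lambda$ is the sum of two Dirichlet-to-Neumann maps. It is therefore a classical pseudodifferential operator with principal symbol $2|\omega|$, where $\omega$ is the cotangent variable [22, Ch. 7]. We pull (4.1) back to $\Gamma_0$ by the normal motion. It becomes $-\partial_tp+\mathcal A(t)p=g$, where $\mathcal A(t)$ is a smooth family of operators of order three with positive principal symbols $|\omega|_t^3$.

Fix $m>8(d-1)$ and an integer $j\ge0$. For large complex $s$ with $|\arg s|\le3\pi/4$, the symbol $(s+(1+|\omega|_t^2)^{3/2})^{-1}$ defines a parametrix of $s+\mathcal A(t)$. On $W^{j,m}(\Gamma_0)$, its norm is $O(|s|^{-1})$ and its remainders have norm $O(|s|^{-1/3})$. After a shift, the operators $\mathcal A(t)$ are thus uniformly sectorial, with the common domain $W^{j+3,m}(\Gamma_0)$.

The theorem of Sobolevskii and Tanabe [18, Sects. 5.6–5.7] provides a backward evolution operator $\mathcal U(t,s)$, $t<s$, such that
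$$p(t)=\int_t^{t_1}\mathcal U(t,s)g(s)\,ds,\qquad\|\mathcal U(t,s)\|_{L^m\to L^m}+(s-t)\|\mathcal U(t,s)\|_{L^m\to W^{3,m}}\le C.$$
Applying it for every $j$ gives the asserted regularity.

Since $21/8-(d-1)/m>5/2$, we have $\|\cdot\|_{C^{2,1/2}}\le C\|\cdot\|_{W^{3,m}}^{7/8}\|\cdot\|_m^{1/8}$. Hence
$$\|p(t)\|_{C^{2,1/2}}\le C\int_t^\infty(s-t)^{-7/8}\exp(-\lambda s)\,ds\le C\lambda^{-1/8}\exp(-\lambda t).$$
Finally, we take the $H^{3/2}(\Gamma_0)$ scalar product of the equation with $p$. Gårding's inequality and Gronwall's lemma bound $p$ in $L^2(0,t_1;H^3(\Gamma_0))$ by the $L^2$ norm of $g$. The equation then gives the second estimate in (4.2). ∎

PROOF OF THEOREM 2.4: Let $\delta\le\delta_0\le1$. By (2.5), Section 3 applies at almost every time with a fixed $E^*$. Let $A$ and $\sigma$ be as in Corollary 3.3 and Lemma 3.4. By (3.2) and (3.7),
$$N(0)^2\le C\delta,\qquad\widetilde{\mathcal J}(0)\le C\delta.$$
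The function $N$ is continuous. For small $\delta_0$, there is therefore a largest $T^*\in(0,T]$ such that $N+\varepsilon\le\sigma$ on $[0,T^*]$. We work on this interval, with constants independent of $T^*$, and put $G:=\mathcal E+N^2$.

By (1.4), the pair $(\chi,\bar\mu)$ satisfies (2.2). Hence
$$\int_\Omega(\rho-\chi)\Phi\,\Big|_0^t=\int_0^t\!\!\int_\Omega\big((\rho-\chi)(\partial_t\Phi+u\cdot\nabla\Phi)-\nabla\tilde\mu\cdot\nabla\Phi\big)\tag{4.3}$$
for smooth $\Phi$. By approximation, uniformly and in $H^1$ of space-time, (4.3) also holds for Lipschitz continuous $\Phi$.

FIRST ESTIMATE: The area of the interface satisfies
$$\frac d{dt}\,2|\Gamma_t|=-2\int_{\Gamma_t}\kappa V=-\int_\Omega|\nabla\bar\mu|^2+\int_\Omega\chi\,u\cdot\nabla\bar\mu.$$
We combine this with (2.4) and with (4.3) for $\Phi=\bar\mu$. The result is
$$\mathcal J(t)-\mathcal J(0)+\int_0^tD^2\le\int_0^t\!\!\int_\Omega\big((\rho u-\nabla\bar\mu)\cdot\nabla\tilde\mu-(\rho-\chi)\partial_t\bar\mu\big).$$
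By (2.1) and (1.4),
$$\int_\Omega(\chi u-\nabla\bar\mu)\cdot\nabla\tilde\mu=-2\int_{\Gamma_t}\tilde\mu\,V.$$
Lemma 3.4 with $\eta=V$ bounds this by $CR$, because $\|w\|_1\le CL$. The remaining terms are at most
$$C\|\rho-\chi\|_2D+C\|\rho-\chi\|_1\le CR.$$

In addition, (2.2) gives $(N^2)'\le2N(D+C\|\rho-\chi\|_2)$. Young's inequality and (3.7) now yield
$$\widetilde{\mathcal J}(t)+\frac12\int_0^tD^2\le C\delta+C\int_0^t(G+L).$$
By (3.13) and Gronwall's lemma,
$$G(t)+\int_0^tD^2\le C\delta+C\int_0^tL\qquad\text{for a.e. }t\in(0,T^*).\tag{4.4}$$

Without the term $G(t)$, this inequality holds for every $t$, by continuity. We integrate it over $[0,t_1]$, $t_1\le T^*$, against the probability measure consisting of $\lambda\exp(-\lambda t)\,dt$ and a mass $\exp(-\lambda t_1)$ at $t_1$. This gives
$$\int_0^{t_1}\exp(-\lambda t)D^2\,dt\le C\delta+C\int_0^{t_1}\exp(-\lambda t)L\,dt,\tag{4.5}$$
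with $C$ independent of $\lambda\ge1$.

SECOND ESTIMATE: Let $g$ and $p$ be as in Lemma 4.1, and put $P:=\mathcal Hp$. This function is Lipschitz continuous in space and time. On each side of $\Gamma_t$, the derivative $\partial_tP$ is harmonic and has the trace $\partial_t^\circ p-V\partial_nP^\pm$. It also satisfies the Neumann condition on $\partial\Omega$. The maximum principle, (3.18) and (4.2) therefore give
$$\|P\|_\infty+\|\nabla P\|_\infty+\|\partial_tP-\mathcal H\partial_t^\circ p\|_\infty+\|\Lambda p\|_{C^{1,1/2}}\le C\lambda^{-1/8}\exp(-\lambda t).\tag{4.6}$$
The operator $(\Delta_\Gamma-1)^{-1}$ is bounded from $L^\infty$ to $C^{1,1/2}$. Thus (4.1) and (4.6) also imply
$$\|(\Delta_\Gamma-1)^{-1}\partial_t^\circ p\|_{C^{1,1/2}}\le C\exp(-\lambda t).\tag{4.7}$$

We insert $\Phi=P$ in (4.3) and use (2.1) and (4.1). This yields
$$\int_0^{t_1}\!\!\int_{\Gamma_t}wg=\int_\Omega(\rho_0-\chi(0))P(0)+\int_0^{t_1}(I_1+I_2+I_3+I_4),$$
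where
$$\begin{aligned}I_1&:=\int_\Omega(\rho-\chi)\big(\partial_tP+u\cdot\nabla P-\mathcal H\partial_t^\circ p\big),&I_2&:=-\int_{\Gamma_t}\big(\tilde\mu\,\Lambda p+\tfrac12w\,\Delta_\Gamma\Lambda p\big),\\ I_3&:=\int_\Omega(v-\chi)\,\mathcal H\partial_t^\circ p-\int_{\Gamma_t}w\,\partial_t^\circ p,&I_4&:=\int_\Omega(\rho-v)\,\mathcal H\partial_t^\circ p.\end{aligned}$$

The initial term is at most $C\delta$. By (4.6), (3.7) and Lemma 3.4 with $\eta=\Lambda p$,
$$|I_1|+|I_2|\le C\lambda^{-1/8}\exp(-\lambda t)\,(\varepsilon+\mathcal E+L+D^2).$$
By (3.21), (4.7) and (3.13), for every $\gamma\in(0,1)$,
$$|I_3|\le\exp(-\lambda t)\big(\gamma L+C_\gamma(G+\varepsilon)\big).$$
By (3.20) and (4.2),
$$\int_0^{t_1}|I_4|\le C\Big(\int_0^{t_1}(\varepsilon^2+\varepsilon\mathcal E)\Big)^{1/2}\le C\varepsilon+C\int_0^{t_1}\mathcal E.$$

The supremum of $\int_0^{t_1}\int_{\Gamma_t}wg$ over the admissible $g$ is $\int_0^{t_1}\exp(-\lambda t)\|w\|_1\,dt$. Using (3.9) and (4.5), we arrive at
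$$\int_0^{t_1}\exp(-\lambda t)L\,dt\le C_2\big(\lambda^{-1/8}+\gamma\big)\int_0^{t_1}\exp(-\lambda t)L\,dt+C_\gamma\Big(\delta+\int_0^{t_1}G\Big),$$
where $C_2$ depends on neither $\lambda$ nor $\gamma$. We fix these two parameters so that $C_2(\lambda^{-1/8}+\gamma)\le1/2$. Then
$$\int_0^{t_1}L\le C\delta+C\int_0^{t_1}G\qquad\text{for all }t_1\le T^*.\tag{4.8}$$

CONCLUSION: Inserting (4.8) in (4.4) and applying Gronwall's lemma once more, we obtain
$$\operatorname*{ess\,sup}_{(0,T^*)}G+\int_0^{T^*}(D^2+L)\le C\delta.$$
If $\delta_0$ is small, this gives $N+\varepsilon\le\sigma/2$ on $[0,T^*]$, so $T^*=T$. Now (2.7) follows from (3.7) and (3.14). Estimate (2.8) follows from (3.7), (3.13) and the continuity of $\rho-\chi$ in time with values in $L^2(\Omega)$. ∎

**Remark 4.2.** The order $\varepsilon$ cannot be improved. The two traces of $f=|v-\chi|$ on $\Gamma_t$ add up to $2$, and $\|\nabla v\|_2^2\le C/\varepsilon$. The trace inequality for $f^2$ on both sides gives
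$$2|\Gamma_t|\le C\int_\Omega\big(f^2+f|\nabla v|\big)\le C\sqrt{L/\varepsilon}.$$
By (3.2), every solution covered by Theorem 2.4 satisfies $\|\rho-\chi\|_{L^1(Q)}\ge\varepsilon/C$.

The argument also applies at $\varepsilon=0$. By a *varifold solution* of (1.4) with data $(\rho_0,E_0)$ we mean a triple $(\rho,\mu,\mathcal V)$ with the following properties. First,
$$\rho\in L^\infty(0,T;BV(\Omega;\{\pm1\}))\cap H^1(0,T;H^1(\Omega)^*),\qquad\mu\in L^2(0,T;H^1(\Omega)),$$
and (2.2) holds with $\rho(0)=\rho_0$. Second, $(\mathcal V_t)$ is a measurable family of finite nonnegative measures on $\overline\Omega\times\mathbb S^{d-1}$. For almost every $t$ and all $X\in C_c^1(\Omega)^d$, it satisfies
$$\int X\cdot a\,d\mathcal V_t(x,a)=-\int_\Omega\rho\operatorname{div}X,\qquad\int\big(\operatorname{div}X-a\cdot(\nabla X)a\big)\,d\mathcal V_t(x,a)=\int_\Omega\rho\operatorname{div}(\mu X).$$
Third, (2.4) holds with the total mass of $\mathcal V_t$ in place of $E(\rho(t))$ and with $E_0$ in place of $E(\rho_0)$.

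No rectifiability of $\mathcal V_t$ is required. This notion differs from the De Giorgi type formulation used in [11].

**Theorem 4.3.** *Let $d\ge2$ and assume* (A1) *and* (A3). *Then* (2.7) *holds for every varifold solution for which*
$$\delta:=\|\rho_0-\chi(0)\|_1+(E_0-2|\Gamma_0|)^+$$
*is sufficiently small. In particular, $\delta=0$ implies $\rho=\chi$.*

PROOF: Put $\varepsilon=0$, $v=\rho$ and $\mathcal E:=\int(1-\xi\cdot a)\,d\mathcal V_t$. Then (2.5), (3.7), (3.8) and (3.14) remain valid.

Fix $t$ and let $W$ be the quartic potential. By [15], there are $\rho_\varepsilon\in H^1(\Omega)$ with $|\rho_\varepsilon|\le1$ such that $\rho_\varepsilon\to\rho(t)$ in $L^1$ and $E(\rho_\varepsilon)\to|\nabla\rho(t)|(\Omega)$. Their relative energies converge to
$$|\nabla\rho(t)|(\Omega)+\int_\Omega\rho(t)\operatorname{div}\xi\le\mathcal E.$$
The corresponding quantities $L$, $S$, $N$ and $w$ converge as well. Hence (3.9), (3.10), (3.17) and (3.21) hold for $\rho(t)$, after halving $\sigma_\gamma$. Corollary 3.3 follows as before.

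The inequality (3.16) is purely algebraic. It holds for $|a|=b=e=1$, with $a$ in place of $\nabla v$. Integrating it against $\mathcal V_t$, we obtain Lemma 3.4 by the same argument. The proof of Theorem 2.4 now applies, with $I_4=0$. ∎
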